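\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Pin}{\operatorname{Pin}}
\let\vhi=\varphi

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Even orthogonal groups as framed boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Becker and Schultz conjectured that a compact connected Lie group of large rank,
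with its left invariant framing, is a framed boundary. We prove this for the
even special orthogonal groups, with the optimal bound: $\SO(n)$ bounds for
every even $n\ge4$. We also show that $\Spin(n)$ bounds for every even $n\ge8$
with $n\not\equiv6\pmod 8$. The main step uses bundles over $\RR P^2$,
$\RR P^4$ and $\CC P^2$ whose fibres are quotients of the group.
\end{abstract}

\maketitle

\section{Introduction}

Our first result settles a conjecture of Becker and Schultz \cite{BS78} for the
special orthogonal groups in even dimension:

\begin{thmA}   \label{thm:SO}
 Let $n\ge4$ be even. Then
 \[ [\SO(n)]=0. \]
\end{thmA}

Here, for a compact Lie group $G$ of dimension $d$, we write $[G]$ for the
element of the stable stem $\pi_d^s$ represented by $G$ with its left invariant
framing. The bound on $n$ is sharp, as $[\SO(2)]=\eta$.
\medskip

The problem of identifying $[G]$ goes back to Gershenson \cite{Ge74} and
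Atiyah--Smith \cite{AS74}. Groups of small rank give interesting elements (see
\cite{Wo76} and the table in \cite{Os82}), and the conjecture of \cite{BS78}
predicts that $[G]=0$ for all connected $G$ of sufficiently large rank. Knapp
\cite{Kn78} bounded the Adams filtration of $[G]$ from below by the rank, and
Ossa \cite{Os82} proved that $72[G]=0$. For the groups considered here the outer
automorphism gives $2[G]=0$ at once, so the whole problem is to remove this last
factor~$2$.

Minami \cite{Mi16,Mi22} has claimed the vanishing of $[G]$ for a long list of
groups, including $\SO(n)$ and $\Spin(n)$ with $n\ge8$, by applying Ossa's method
to a suitable circle subgroup. To our knowledge the journal article was later
retracted, and Remark~\ref{rem:ossa} shows that the linear relations provided by
that method cannot by themselves force $[G]=0$. We use nothing from these papers.
\medskip

For the simply connected groups we obtain three of the four even residue classes
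modulo~$8$:

\begin{thmA}   \label{thm:Spin}
 Let $n\ge8$ be even with $n\not\equiv6\pmod8$. Then
 \[ [\Spin(n)]=0. \]
\end{thmA}

If $8$ divides $n$, then $\Spin(n)$ bounds an interval bundle. In the other cases
we write $G$ as a principal $S^1$- or $S^3$-bundle over a manifold $X$ which is
framed after localising at $2$. The outer automorphism yields a bundle with fibre
$X$ over $\RR P^2$ or $\RR P^4$, and removing a disc from the base shows that
$[G]$ is a multiple of $\eta[X]$ or $\nu[X]$ respectively. In the first case $X$
bounds. In the second, a bundle over $\CC P^2$ shows that $\nu[X]=0$. The
description of circle bundles by the $J$-homomorphism comes from L\"offler--Smith
\cite{LS74} and Knapp \cite{Kn78}, and the idea of combining it with the Adams
conjecture from Ossa \cite{Os82}. We also let groups act on $G$ from both sides
at once, in the manner of Gromoll--Meyer \cite{GM74}.

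We have not been able to decide the case of $\Spin(n)$ with $n\equiv6\pmod8$ and
$n\ge14$. There our argument shows only that a certain twist of the left
invariant framing bounds (Proposition~\ref{prop:six}).
\medskip

Section~\ref{sec:prelim} sets up the bordism relations and the notation for
two-sided actions. The two theorems are proved in Section~\ref{sec:proof}, and
Section~\ref{sec:excluded} discusses the cases which they leave out.

\section{Preliminaries}   \label{sec:prelim}

Throughout, $n$ is even and $G$ is $\SO(n)$ or $\Spin(n)$, with Lie algebra
$\fg$. Let $\hat G$ be $\OO(n)$ or $\Pin(n)$ respectively, and let
$\pi:\hat G\to\OO(n)$ be the standard map. Let $\theta$ be the involution of $G$
given by conjugation with an element of $\hat G$ lying over the reflection in the
last coordinate. We write $\sigma$ for the sign representation of the group $C_2$
and for the associated real line bundles.

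The automorphism $\theta$ changes the left invariant framing by a constant matrix
of determinant $(-1)^{n-1}=-1$. Hence $2[G]=0$, and it suffices to prove our
theorems at the prime $2$. From now on stable homotopy and cohomotopy are
localised at~$2$.

\subsection{Framings at the prime $2$.}
A \emph{trivialisation} of a virtual real vector bundle over a finite complex $Y$
is a stable fibre homotopy trivialisation of its fibrewise $2$-localised sphere
bundle, or equivalently a Thom class in $2$-local stable cohomotopy. An
\emph{equivalence} $\alpha\simeq\beta$ is a trivialisation of $\alpha-\beta$.
In particular, trivial summands may be ignored, and stable bundle isomorphisms
give equivalences. The elements of $KO(Y)$ which admit a trivialisation form a
subgroup. By the Adams conjecture \cite{Qu71}, it contains $\psi^3\alpha-\alpha$
for every $\alpha\in KO(Y)$.

A \emph{$2$-framing} of a compact manifold is a trivialisation of its stable
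normal bundle, or equivalently of its tangent bundle. A closed $2$-framed
manifold $(X,\vhi)$ has a fundamental class in $\pi_*^s(X_+)$. We write
$\langle u,X\rangle$ for the value of a stable cohomotopy class $u$ on it, and
$[X,\vhi]=\langle1,X\rangle$. If $\vhi$ extends over a null-bordism then
$[X,\vhi]=0$. Multiplying $\vhi$ by a constant unit of $\ZZ_{(2)}$ multiplies
$[X,\vhi]$ by that unit.

Twisting a $2$-framing by $w\in KO^{-1}(X)$ multiplies the Thom class by a unit
$J(w)\in\pi^0_s(X)$, where $J(w+w')=J(w)J(w')$. Now let $k\ge1$ and let
$w\in KO^{-1}(S^k\times X)$ vanish on $*\times X$. Then $J(w)=1+s(w)$ with
$s(w)\in\tilde\pi_s^0(S^k\wedge X_+)=\pi_s^{-k}(X)$. Since products vanish in a
suspension, $s(-w)=-s(w)$. If $f$ is a framing of $S^k$, its fundamental class in
$\pi_k^s(S^k_+)=\pi_k^s\oplus\ZZ_{(2)}$ is $([S^k,f],\pm1)$. So the product
framing twisted by $w$ satisfies
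\begin{equation}   \label{eq:twist}
 [S^k\times X,(f\times\vhi)^w]=[S^k,f]\,[X,\vhi]\pm\langle s(w),X\rangle.
\end{equation}

\subsection{Three bordism relations.}
Let $\FF$ be $\CC$ or $\HH$, let $d=\dim_\RR\FF$, and let $E$ be a right
$\FF$-line bundle with a metric over a closed $2$-framed manifold $(X,\vhi)$. At
a point $v$ of the sphere bundle $S(E)$, the map $m:q\mapsto vq$ identifies $\FF$
with the fibre of $E$. Thus
\[ TS(E)\oplus\RR\cong TX\oplus E\cong TX\oplus\FF, \]
and $\vhi$ induces a $2$-framing $\vhi_E$ of $S(E)$. Let
$\iota_E\in KO^{-1}(S(\FF)\times X)$ be the class of the real bundle automorphism
$(q,v)\mapsto(q,vq)$. It vanishes on $\{1\}\times X$. For $\FF=\CC$ the following
lemma is the formula from \cite{LS74,Kn78} mentioned above.

\begin{lem}   \label{lem:hopf}
 We have $[S(E),\vhi_E]=\pm\langle s(\iota_E),X\rangle$.
\end{lem}

\begin{proof}
Over the product of the total space of $\FF\oplus E$ with $[-1,1]$, consider the
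section
\[ h(q,v,t)=(|v|^2-|q|^2-t,\ vq) \]
of the pull-back of $\RR\oplus E$. Its zero set is compact. At $t=-1$ and $t=1$
it is transverse to zero, with zero sets $S(\FF)\times X$ and $S(E)$ respectively.
A compactly supported perturbation away from the ends gives a bordism $W$ between
these two manifolds, with a map to $X$ and an isomorphism
\[ TW\oplus\RR\oplus E\cong TX\oplus\FF\oplus E\oplus\RR. \]
Cancelling $E$, we see that $\vhi$ induces a $2$-framing of $W$.

Along $S(\FF)\times X$ the derivative of $h$ in the direction of $E$ is
$v\mapsto vq$. So, up to sign, this end carries the product of the bounding
framing of $S(\FF)$ with $\vhi$, twisted by $\pm\iota_E$. By \eqref{eq:twist} it
represents $\pm\langle s(\iota_E),X\rangle$.

Along $S(E)$ the derivative in the direction of $\FF$ is $m$. So, up to sign,
this end carries $\vhi_E$ twisted by the interchange of the two summands of
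$E\oplus E$. The interchange is homotopic to $1\oplus(-1)$, and hence to the
identity through multiplication by unit complex numbers. The lemma follows.
\end{proof}For a smooth fibre bundle $Z\to B$ we write $T_vZ$ for the tangent bundle along
the fibres.

\begin{lem}   \label{lem:RP}
 Let $Z\to\RR P^d$ be a smooth fibre bundle with closed fibre $X$, and let $E$ be
 a right $\FF$-line bundle over $Z$. Suppose given an equivalence
 \[ T_vZ\simeq(\sigma-1)\otimes_\RR E+a\sigma\qquad\text{with }a\equiv-1\pmod d. \]
 Let $\vhi$ be the $2$-framing of $X$ obtained by restriction, using a basis of
 the fibre of $\sigma$. Then
 \[ [S(E|_X),\vhi_E]\in\pi^s_{d-1}\cdot[X,\vhi]. \]
\end{lem}

\begin{proof}
Regard $\RR P^d$ as the space of real lines in $\RR\oplus\FF$, with $X$ the fibre
over $[1:0]$. It is the union of the disc $D=\{[1:q]\mid|q|\le1\}$ and of
$M=\{[t:q]\mid|t|\le|q|\}$, which meet in $S(\FF)$. Over $M$ the coordinate $q$
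is non-zero on the tautological line $\sigma$, so
\[ \mu:\sigma\otimes_\RR E\to E,\qquad(t,q)\otimes v\mapsto vq, \]
is an isomorphism of real bundles over $Z|_M$. In the same way
$d\sigma\cong\sigma\otimes\FF$ is trivial over $M$. Therefore
$TM+a\sigma=(d+1+a)\sigma-1$ is stably trivial, and we fix a stable trivialisation
of it. Together with $\mu$ and the equivalence
\[ T(Z|_M)\simeq(TM+a\sigma)+(\sigma\otimes E-E), \]
this gives a $2$-framing of $Z|_M$.

Over $D$ we trivialise $\sigma$ by the section $(1,q)$. We may identify $Z|_D$
with $D\times X$ and $E$ with the pull-back of $E|_X$. The given equivalence is
then homotopic to the pull-back of $\vhi$, and over $\partial D$ the map $\mu$
becomes $v\mapsto vq$. Hence the boundary of $Z|_M$ is $S(\FF)\times X$ with the
$2$-framing $(f\times\vhi)^{\pm\iota_E}$, for some framing $f$ of $S(\FF)$. By
\eqref{eq:twist},
\[ [S(\FF),f]\,[X,\vhi]\pm\langle s(\iota_E),X\rangle=0, \]
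and we conclude with Lemma~\ref{lem:hopf}.
\end{proof}

\begin{lem}   \label{lem:CP}
 Let $Z\to\CC P^2$ be a smooth fibre bundle with closed fibre $X$, and let
 $\delta$ be the real plane bundle underlying the Hopf line bundle. Suppose given
 an equivalence $T_vZ\simeq3\delta$, and let $\vhi$ be the induced $2$-framing of
 $X$. Then $\nu[X,\vhi]=0$.
\end{lem}

\begin{proof}
Stably, $T\CC P^2+3\delta=6\delta$. The complement $M$ of an open disc in
$\CC P^2$ is homotopy equivalent to $S^2$, so $6\delta$ is trivial over $M$. A
choice of trivialisation exhibits $6\delta$ as the pull-back of an element of
$\widetilde{KO}(S^4)$. This element is three times a generator, because the first
Pontryagin numbers of $6\delta$ and of a generator are $6$ and $\pm2$. We obtain
a $2$-framing of $Z|_M$ with boundary $(S^3\times X,f\times\vhi)$, where $f$
differs from the bounding framing by three times a generator of $\pi_3(\SO)$.
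Thus $3\nu[X,\vhi]=0$, and $3$ is invertible.
\end{proof}

\subsection{Two-sided actions and negligible representations.}
A \emph{two-sided action} of a compact Lie group $K$ on $G$ is an action of the
form
\[ k\cdot g=l(k)\,g\,r(k)^{-1}, \]
where $(l,r)$ is a homomorphism from $K$ to the quotient of $\hat G\times\hat G$
by the diagonal copy of $\ker\pi$, and $l(k)$, $r(k)$ lie in the same component
of $\hat G$. Then $\pi l$ and $\pi r$ are real representations $V_l$ and $V_r$ of
$K$. We will use two immediate facts:
\begin{itemize}
\item The left invariant framing is a $K$-isomorphism $TG\cong G\times\fg$, where
 $K$ acts on $\fg$ as $\Lambda^2V_r$.
\item The map $(g,v)\mapsto(g,\pi(g)v)$ is a $K$-isomorphism
 $G\times V_r\cong G\times V_l$.
\end{itemize}

Let $S$ be a closed $K$-manifold with base point $s_0$, such that $K$ acts freely
on $G\times S$, and set $Y=(G\times S)/K$. We use the same symbol for an element
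of $RO(K)$ and for the associated virtual bundle. The principal bundle
$G\times S\to Y$ has a canonical section along the map $G=G\times\{s_0\}\to Y$,
so it extends over the mapping cone $C$ of this map.

We call $\alpha\in RO(K)$ \emph{negligible} if its associated virtual bundle over
$C$ admits a trivialisation, and we write $\alpha\equiv\beta$ if $\alpha-\beta$
is negligible. The negligible elements form a subgroup containing the trivial
representations. If $\alpha\equiv\beta$, then there is an equivalence
$\alpha\simeq\beta$ over $Y$ whose pull-back to $G$, where both sides are product
bundles, extends over the cone on $G$ and is therefore constant. Thus we may
simplify tangent bundles by such equivalences without changing the framing of
$G$, apart from a constant unit.

\begin{lem}   \label{lem:negl}
 In the above situation:
 \begin{enumerate}[\rm(a)]
  \item $\psi^3\alpha\equiv\alpha$ for all $\alpha\in RO(K)$.
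  \item If $\alpha,\beta\in RO(K)$ have dimension $0$ and $\alpha$ maps to $0$ in
   $KO(Y)$, then $\alpha\beta\equiv0$.
  \item The elements $V_l-V_r$ and $\lambda^2(\pm(V_l-V_r))$ map to $0$ in $KO(Y)$.
 \end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the Adams conjecture for $C$. In (b), $\beta$ defines an element of
the relative group $\widetilde{KO}(C)=KO(Y,G)$, on which $KO(C)$ acts through its
restriction to $KO(Y)$. So $\alpha\beta$ is zero in $KO(C)$. Part (c) follows from
the second fact above, as $RO(K)\to KO(Y)$ is a map of $\lambda$-rings.
\end{proof}

\section{Proofs of Theorem~\ref{thm:SO} and Theorem~\ref{thm:Spin}.}   \label{sec:proof}

We begin with a criterion which serves for both theorems. Let $A$ denote the
standard representation of $\SO(3)$, which is also its adjoint representation,
and put $v=A-3$.

\begin{prop}   \label{prop:SO3}
 Suppose given a two-sided action of $K=\SO(3)\times C_2$ on $G$ such that
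 $\SO(3)$ acts freely. Let $S=S^2$, with $\SO(3)$ acting trivially and $C_2$
 antipodally. If
 \[ \fg\equiv(\sigma-1)A+b\sigma \]
 for some even integer $b$, then $[G]=0$.
\end{prop}

\begin{proof}
Fix an equivalence $\fg\simeq(\sigma-1)A+b\sigma$ over $Y$ whose pull-back to $G$
is constant. On the fibre $G/\SO(3)$ of $Y\to\RR P^2$, where $\sigma$ is trivial,
it restricts to a trivialisation $u$ of $\fg$.

Let $T=\SO(2)\le\SO(3)$, with Lie algebra $\ft$. Then $A|_T=\xi+1$, where $\xi$ is
the standard complex character. The manifold $Z=(G\times S^2)/(T\times C_2)$
fibres over $\RR P^2$ with fibre $X=G/T$. The vector field generating the action
of $T$ gives $T_vZ\oplus\RR\cong\fg$, so pulling back along $Z\to Y$ we obtain
\[ T_vZ\simeq(\sigma-1)\otimes\xi+(b+1)\sigma. \]
The induced $2$-framing $\vhi$ of $X$ is the pull-back of $u$. We have
$S(\xi|_X)=G$, and $\vhi_\xi$ is the left invariant framing up to a constant
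unit. By Lemma~\ref{lem:RP}, $[G]$ is a multiple of $\eta[X,\vhi]$.

It remains to see that $[X,\vhi]=0$. Choose a unit vector $a\in\ft\subset A$. As
its stabiliser is $T$, the manifold $X$ is the boundary of the disc bundle $N$ of
$A$ over $G/\SO(3)$. A connection gives
\[ TN\cong T(G/\SO(3))\oplus A\cong\fg, \]
so $u$ defines a $2$-framing of $N$. We now have two isomorphisms
$TX\oplus\RR\cong\fg$, the one defining $\vhi$ and the one coming from $N$. Up to
the sign of the summand $\RR=\ft$, they differ by the automorphism
$y\mapsto\pm[y,a]$ of the summand $\ft^\perp\cong\xi$ of $A$. This is
multiplication by a non-zero complex number, so it is homotopic to the identity.
Hence $\pm\vhi$ extends over $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SO}]
Let $\SO(3)$, embedded in the first three coordinates, act on $G=\SO(n)$ by left
translation, and let $C_2$ act by $\theta$. These actions commute since $n\ge4$.
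Here
\[ V_l=A+\sigma+(n-4)\qquad\text{and}\qquad V_r=\sigma+(n-1). \]
Since $V_l-V_r=v$, Lemma~\ref{lem:negl}(b),(c) gives $(\sigma-1)v\equiv0$.
Consequently
\[ \fg=\Lambda^2V_r\equiv(n-1)\sigma\equiv(\sigma-1)A+(n-4)\sigma, \]
and Proposition~\ref{prop:SO3} applies.
\end{proof}

This action does not lift to $\Spin(n)$. For the spin groups we treat the residue
classes of $n$ one at a time.

\begin{prop}   \label{prop:zero}
 If $n\equiv0\pmod8$ and $n\ge8$, then $[\Spin(n)]=0$.
\end{prop}

\begin{proof}
Let $f_1,\ldots,f_n\in\Pin(n)$ be the standard Clifford generators. The element
$c=f_2f_3f_4f_5$ commutes with $f_1$ and has square $1$. So
$g\mapsto cf_1gf_1^{-1}$ defines a two-sided action of $K=C_2$ on $G=\Spin(n)$,
with
\[ V_l=5\sigma+(n-5)\qquad\text{and}\qquad V_r=\sigma+(n-1). \]
A fixed point would give an isomorphism $V_r\cong V_l$ of representations, so the
action is free and we may take $S$ to be a point. By Lemma~\ref{lem:negl}(b),(c),
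the element
\[ (V_l-V_r)(\sigma-1)=4(\sigma-1)^2=-8(\sigma-1) \]
is negligible. Now $G$ is the boundary of the disc bundle of $\sigma$ over
$Y=G/C_2$. The tangent bundle of this disc bundle is the pull-back of
$\fg+\sigma\equiv n\sigma\equiv0$. So it has a $2$-framing which restricts to the
left invariant framing of $G$, up to a constant unit.
\end{proof}

\begin{prop}   \label{prop:two}
 If $n\equiv2\pmod8$ and $n\ge10$, then $[\Spin(n)]=0$.
\end{prop}

\begin{proof}
The representations $3A+(n-9)$ and $A+(n-3)$ lift to homomorphisms
$l,r:\Spin(3)\to\Spin(n-1)\le\Spin(n)$. Both involve an odd number of copies of
$A$, so both send $-1$ to $-1$. They therefore define a two-sided action of
$\SO(3)$ on $G=\Spin(n)$. It is free, because a non-trivial rotation has fixed
spaces of different dimensions in the two representations, and it commutes with
$\theta$. For the resulting action of $\SO(3)\times C_2$ we have $V_l-V_r=2v$ and
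\begin{equation}   \label{eq:adjoint}
 \fg=\Lambda^2\big(A+\sigma+(n-4)\big)\equiv(n-2)v+(\sigma-1)A+(n-4)\sigma.
\end{equation}
By Proposition~\ref{prop:SO3} it is enough to show that $8v\equiv0$.

We have $\lambda^2v=A-3A+6=-2v$, and so $\lambda^2(2v)=v^2-4v$. By
Lemma~\ref{lem:negl}(c), both $2v$ and $v^2$ map to $0$ in $KO(Y)$. The character
of $v$ on the maximal torus is $x+x^{-1}-2$, whence $\psi^3v=9v+6v^2+v^3$. Thus
\[ 8v=(\psi^3v-v)-(2v)(3v)-v^2\cdot v \]
is negligible by Lemma~\ref{lem:negl}(a),(b).
\end{proof}

\begin{prop}   \label{prop:four}
 If $n\equiv4\pmod8$ and $n\ge12$, then $[\Spin(n)]=0$.
\end{prop}

\begin{proof}
Embed $\U(2)$ in $\SU(3)\le\Spin(6)\le G=\Spin(n)$ by
$k\mapsto\operatorname{diag}(k,\det k^{-1})$. Let $K=\U(2)\times C_2$ act on $G$,
the first factor by $k\cdot g=gk^{-1}$ and the second by $\theta$. Take
$S=S^4\times S^5$, where $K$ acts on $S^4$ through the antipodal action of $C_2$,
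and on $S^5\subset\CC^3$ through the determinant of $\U(2)$. Then $Y$ fibres over
$\RR P^4\times\CC P^2$ with fibre $X=G/\SU(2)$.

Let $V$ and $\delta$ be the real representations of $\U(2)$, of dimensions $4$
and $2$, underlying the standard representation and the determinant. We write $A$
for $\mathfrak{su}(2)$, so that $T_vY=\fg-A$. Set
\[ U=V+\delta,\qquad e_1=U-6,\qquad w=\delta-2. \]
Then $V_r=U+\sigma+(n-7)$ and $V_r-V_l=e_1$. We claim that
\begin{equation}   \label{eq:claim}
 w^2\equiv0,\qquad e_1w\equiv0,\qquad 8e_1\equiv0.
\end{equation}

The projection $Y\to\CC P^2$ is constant on $G$ and so extends to $C$, and the
bundle $\delta$ on $C$ is pulled back from the Hopf bundle. In $KO(\CC P^2)$ we
have $w^2=0$: this ring is torsion-free, and the complexification of $w$ has
Chern character concentrated in degree $4$. Hence $w^2\equiv w^3\equiv0$. Also
$e_1\beta\equiv0$ for every $\beta$ of dimension $0$, by Lemma~\ref{lem:negl}.

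For the last part of the claim, let $x_1,x_2,x_3$ be the weights of $\CC^3$, so
that $x_1x_2x_3=1$, and put $z_i=x_i+x_i^{-1}-2$. As characters, $e_1=z_1+z_2+z_3$
and $w=z_3$. The other elementary symmetric functions of the $z_i$ satisfy
\[ e_2=\lambda^2e_1+2e_1\qquad\text{and}\qquad e_3=e_1^2-4e_2, \]
the first because $\lambda^2z_i=-2z_i$, and the second by expanding with
$x_1x_2x_3=1$. In particular they lie in $RO(K)$, and $e_2$ maps to $0$ in
$KO(Y)$. Since $w$ is one of the $z_i$,
\[ e_3=w^3-e_1w^2+e_2w\equiv0,\qquad\text{and then}\qquad4e_2=e_1^2-e_3\equiv0. \]
Finally, summing $\psi^3z_i=9z_i+6z_i^2+z_i^3$ over $i$ gives
\[ \psi^3e_1-e_1=8e_1+6(e_1^2-2e_2)+(e_1^3-3e_1e_2+3e_3)\equiv8e_1. \]
The left hand side is negligible by Lemma~\ref{lem:negl}(a). This proves
\eqref{eq:claim}.

We have $\Lambda^2V=A+\delta+1$, and so, modulo trivial representations,
\[ \Lambda^2U=A+\delta+V\otimes\delta=A+3\delta+2e_1+e_1w-w^2. \]
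Therefore, again modulo trivial representations,
\begin{align*}
 \fg-A&=\Lambda^2U-A+\sigma U+(n-7)U+(n-7)\sigma\\
  &=3\delta+(\sigma-1)U+(n-7)\sigma+\big((n-4)e_1+e_1w-w^2\big).
\end{align*}
The term in brackets is negligible by \eqref{eq:claim}. So there is an equivalence
\[ T_vY\simeq3\delta+(\sigma-1)U+(n-7)\sigma \]
whose pull-back to $G$ is constant. Let $\vhi$ be the $2$-framing which it induces
on $X$.

Over $\RR P^4\times\{*\}$ the manifold $Y$ restricts to
$(G\times S^4)/(\SU(2)\times C_2)$. There $\delta$ is trivial, $V$ is a
quaternionic line bundle, and our equivalence becomes
\[ T_vY\simeq(\sigma-1)\otimes V+(n-5)\sigma. \]
Moreover $S(V|_X)=G$, and the vector fields along the fibres used to define
$\vhi_V$ are the left invariant fields of $\mathfrak{su}(2)$. Hence $\vhi_V$ is
the left invariant framing of $G$ up to a constant unit. As $n-5\equiv-1\pmod4$,
Lemma~\ref{lem:RP} shows that $[G]$ is a multiple of $\nu[X,\vhi]$.

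Over $\{*\}\times\CC P^2$ the bundle $\sigma$ is trivial, and the same equivalence
becomes $T_vY\simeq3\delta$. So $\nu[X,\vhi]=0$ by Lemma~\ref{lem:CP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Spin}]
Combine Propositions~\ref{prop:zero}, \ref{prop:two} and~\ref{prop:four}.
\end{proof}

\section{The excluded cases}   \label{sec:excluded}

Write $L$ for the left invariant framing, and regard $\pi:G\to\SO(n)$ as an
element of $KO^{-1}(G)$.

\begin{prop}   \label{prop:six}
 If $n\equiv6\pmod8$ and $n\ge14$, then $[\Spin(n),L^{2\pi}]=0$.
\end{prop}

\begin{proof}
Since $\theta^*\pi=\pi$, this class is again killed by $2$. Use the action from
the proof of Proposition~\ref{prop:two}. Formula \eqref{eq:adjoint} and the
relation $8v\equiv0$ remain valid, so for either choice of sign
\[ \fg\equiv\pm4v+(\sigma-1)A+(n-4)\sigma. \]
Trivialise $\pm4v=\pm2(V_l-V_r)$ over $Y$ by the bundle isomorphism
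$V_r\cong V_l$, whose pull-back to $G$ is $\pi$. For the appropriate sign we get
an equivalence $\fg\simeq(\sigma-1)A+(n-4)\sigma$ over $Y$ which induces
$L^{2\pi}$ on $G$, up to a constant unit. The proof of Proposition~\ref{prop:SO3}
applies to this equivalence unchanged.
\end{proof}

\begin{exmp}
The lower bounds in Propositions~\ref{prop:two} and~\ref{prop:four} cannot be
dropped, since $[\Spin(2)]=\eta$ and $[\Spin(4)]=[\SU(2)]^2=\nu^2$. So $[\Spin(n)]$
is now determined for every even $n\not\equiv6\pmod8$.
\end{exmp}

\begin{rem}   \label{rem:ossa}
Let $T$ be a circle subgroup of a compact connected semisimple group $G$, and let
$\xi$ be the associated line bundle over the framed manifold $G/T$. Put
$\tau(a)=\langle s(\iota_{\xi^a}),G/T\rangle$, so that $\tau(1)=\pm[G]$. At the
prime $2$, the method of \cite{Os82} rests on the relations
\[ \tau(a)=k\,\tau(ka)\quad(k\text{ odd}),\qquad
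   \sum_{i=1}^N\tau(a_i+b)=N\tau(b), \]
where $a_1,\ldots,a_N$ are the weights of $T$ on a complex representation of $G$.
Since $k^2\equiv1\pmod8$ and $\sum_ia_i=0$, all of these are satisfied by the
function $a\mapsto a\in\ZZ/8$. Hence they do not imply $\tau(1)=0$, whichever
circle is chosen. The same holds if one adds $2\tau(1)=0$, as is seen by reducing
modulo $2$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AS74}
M.~F. Atiyah and L.~Smith, Compact Lie groups and the stable homotopy of spheres.
\emph{Topology} \textbf{13} (1974), 135--142.

\bibitem{BS78}
J.~C. Becker and R.~E. Schultz, Fixed point indices and left invariant framings.
In: \emph{Geometric Applications of Homotopy Theory I}, Lecture Notes in Math.
657, Springer, 1978, 1--31.

\bibitem{Ge74}
H.~H. Gershenson, A problem in compact Lie groups and framed cobordism.
\emph{Pacific J. Math.} \textbf{51} (1974).

\bibitem{GM74}
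D.~Gromoll and W.~Meyer, An exotic sphere with nonnegative sectional curvature.
\emph{Ann. of Math.} \textbf{100} (1974), 401--406.

\bibitem{Kn78}
K.~Knapp, Rank and Adams filtration of a Lie group.
\emph{Topology} \textbf{17} (1978), 41--52.

\bibitem{LS74}
P.~L\"offler and L.~Smith, Line bundles over framed manifolds.
\emph{Math. Z.} \textbf{138} (1974), 35--52.

\bibitem{Mi16}
H.~Minami, On framed simple Lie groups.
\emph{J. Math. Soc. Japan} \textbf{68} (2016).

\bibitem{Mi22}
H.~Minami, A remark on a proof of $[G,L]=0$ for a Lie group $G$.
arXiv:2203.13189.

\bibitem{Os82}
E.~Ossa, Lie groups as framed manifolds.
\emph{Topology} \textbf{21} (1982), 315--323.

\bibitem{Qu71}
D.~Quillen, The Adams conjecture.
\emph{Topology} \textbf{10} (1971), 67--80.

\bibitem{Wo76}
R.~M.~W. Wood, Framing the exceptional Lie group $G_2$.
\emph{Topology} \textbf{15} (1976), 303--320.

\end{thebibliography}

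\end{document}
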